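\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{Zero-surgery characterizes torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\hfhat}{\widehat{\mathit{HF}}}
\newcommand{\cptwo}{\overline{\mathbb{CP}}{}^2}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\begin{abstract}
We prove that $0$ is a characterizing slope for every torus knot, and also for every algebraic knot and every Berge knot. To our knowledge, no knot of genus greater than one was previously known to be determined by its $0$-surgery. The main ingredient is a mod $2$ congruence in the framed instanton homology of $0$-surgery on an arbitrary knot, which we deduce from the Donaldson invariants of the $K3$ surface.
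\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

We call $r\in\Q$ a \emph{characterizing slope} for a knot $K\subset S^3$ if $K$ is the only knot, up to isotopy, on which $r$-surgery produces the oriented manifold $S^3_r(K)$. Few knots are known to have $0$ as a characterizing slope. Gabai's work \cite{gabai} supplies the unknot, the trefoils, and the figure eight. Baldwin and Sivek added $5_2$ \cite{bs-52} and then the first infinite family, consisting of all nearly fibered knots of genus one \cite{bs-zero}. Very recently, Merz and Santoro \cite{merz-santoro} added all twist knots, all untwisted Whitehead doubles, and most twisted ones. Every one of these knots has genus at most one, and the problem is recorded in \cite{bs-traces} as open even for the cinquefoil $T_{2,5}$. Our main result solves it for all torus knots, and so gives examples of every genus:

\begin{theorem} \label{thm:main}
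Let $K$ be a torus knot, an algebraic knot, or a Berge knot, or the mirror of one of these. Then $0$ is a characterizing slope for $K$.
\end{theorem}

Here, an algebraic knot is the link of an irreducible plane curve singularity, and the Berge knots \cite{berge} are the known knots with integral lens space surgeries. The latter include infinitely many hyperbolic knots, such as the $(-2,3,7)$ pretzel knot.

Up to mirroring, each of these is an \emph{L-space knot}, meaning that some positive surgery $Y$ satisfies $\dim\hfhat(Y;\F)=|H_1(Y;\Z)|$, where $\F=\Z/2\Z$. The closest earlier result about such knots is that each is determined by its $0$-trace $X_0(K)$, the $4$-ball with a $0$-framed $2$-handle attached along $K$ \cite[Theorem~1.2]{bs-traces}. Half of that proof involves only the boundary of the trace, and we will make use of it:

\begin{theorem}[{\cite[Theorem~1.4]{bs-traces}}] \label{thm:bs-lspace}
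Two L-space knots with orientation-preservingly homeomorphic $0$-surgeries are isotopic.
\end{theorem}

What remains is to show that a knot with the same $0$-surgery as an L-space knot is itself an L-space knot. The difficulty is that knots with the same $0$-surgery can have very different $4$-dimensional properties, including different slice genera \cite{yasui}. We overcome it using framed instanton homology $I^\#$, and Theorem~\ref{thm:main} will be a special case of the following.

\begin{theorem} \label{thm:general}
Let $K$ be an L-space knot such that
\begin{enumerate}[(i)]
\item \label{i:mod2} $\dim I^\#(S^3_n(K);\F)=n$ for some integer $n>0$, and
\item \label{i:definite} $X_0(K)$ embeds smoothly in a closed, simply connected, negative definite $4$-manifold.
\end{enumerate}
Then $0$ is a characterizing slope for $K$.
\end{theorem}

Condition \ref{i:mod2} says that $K$ is an instanton L-space knot over $\F$; this property is studied in \cite{li-ye,ghosh-me}. It holds if $K$ has a positive integral surgery which is a lens space, or more generally the branched double cover of a quasi-alternating link. Condition \ref{i:definite} is a form of the $0$-positivity of Cochran, Harvey, and Horn \cite{chh}, and it holds for every positive knot. Baldwin and Sivek ask in \cite[Question~1.7]{bs-traces} whether $0$ is a characterizing slope for \emph{every} L-space knot. We do not settle this in full, because we do not know whether every L-space knot satisfies \ref{i:mod2} and \ref{i:definite}.

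The proof goes as follows. The trace $X_0(K)$ determines a class in $I^\#(S^3_0(K);\C)$, which splits into components $y_k(K)$ lying in the generalized $2k$-eigenspaces of a natural operator. If $K$ is an instanton L-space knot, then these span the odd part of this group \cite{bs-lspace}. Thus if $S^3_0(J)\cong S^3_0(K)$, we can write
\[ y_k(J)=c_k\cdot y_k(K), \]
and we would like to know that none of the $c_k$ are zero. Condition \ref{i:definite} forces $c_0=\pm1$. Over $\C$ there is no apparent relation between different eigenspaces, but the class determined by $X_0(J)$ is defined over $\Z$, and the integral homology does not split in the same way. Using \ref{i:mod2}, we show that after clearing an odd denominator the $c_k$ become integers \emph{of the same parity}. They are then all odd, hence nonzero. The congruence responsible for this, Theorem~\ref{thm:parity}, holds for every knot. It was suggested by the relations between coefficients of distinct basic classes conjectured by Mari\~no, Moore, and Peradze \cite{mmp}, though we do not use that conjecture.

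\subsection*{Organization}

In Section~\ref{sec:background} we collect the facts we need about instanton homology and knot traces. In Section~\ref{sec:parity} we use the $K3$ surface to prove the congruence, Theorem~\ref{thm:parity}. We apply it in Section~\ref{sec:lspace} to prove Theorem~\ref{thm:general}, and then in Section~\ref{sec:examples} we check the hypotheses of that theorem for the knots in Theorem~\ref{thm:main}. All manifolds are smooth and oriented, and $\cong$ denotes orientation-preserving diffeomorphism.

\section{Instanton homology and knot traces} \label{sec:background}

We begin with some background, paying attention to integer coefficients. Given a closed, connected $3$-manifold $Y$, we write
\[ \II(Y)=I_*(Y\#T^3;\Z)_\gamma \]
for Floer's instanton homology, defined using the determinant-$1$ gauge group and the $U(2)$ bundle whose first Chern class is dual to $\gamma=S^1\times\{\pt\}\subset S^1\times T^2=T^3$; see \cite[\S5.6]{donaldson}. This is a finitely generated abelian group, with a relative $\Z/8\Z$ grading and an absolute $\Z/2\Z$ grading. Its chain complex is $4$-periodic, and with any coefficients its homology consists of two copies of the framed instanton homology $I^\#(Y)$ \cite{km-yaft,scaduto}. If $b_1(Y)=0$, then $I^\#(Y)$ has Euler characteristic $|H_1(Y;\Z)|$ \cite{scaduto}.

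On $\II(Y)\otimes\C$ there are commuting operators $\mu(h)$ of degree $-2$, for $h\in H_2(Y)$, and $\mu(\pt)$ of degree $-4$. The operator $\iota=\frac12\mu(\pt)$ is an involution \cite[Theorem~9]{froyshov}, and as in \cite{bs-lspace} we identify $I^\#(Y;\C)$ with its fixed subspace. The eigenvalues of $\mu(h)$ on this subspace are even integers. For $a\in\II(Y)$ we set
\[ a^\#=a+\iota a\in I^\#(Y;\C). \]

A cobordism $W$ built from $2$-handles, together with a closed surface $\nu\subset W$ specifying the bundle, induces a homogeneous map $\II(W,\nu)$. We always attach handles away from the $T^3$ summand, and we omit $\nu$ when it is empty. These maps are well-defined and functorial up to sign, and they intertwine the $\mu$-operators of classes which are homologous in the cobordism. In particular they commute with $a\mapsto a^\#$ and induce maps $I^\#(W,\nu)$ on $I^\#(-;\C)$. We will use the following properties of the latter.

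\begin{theorem}[{\cite[Theorem~1.16]{bs-lspace}}] \label{thm:decomposition}
If $b_1(W)=0$, then $I^\#(W,\nu)$ is a finite sum of maps $I^\#(W,\nu;s)$, indexed by homomorphisms $s:H_2(W)\to\Z$, such that:
\begin{enumerate}[(a)]
\item \label{i:eigen} For $h$ in the second homology of the outgoing boundary, $I^\#(W,\nu;s)$ takes values in the generalized $s(h)$-eigenspace of $\mu(h)$.
\item \label{i:adjunction} If $I^\#(W,\nu;s)\neq0$, then $|s(S)|+S\cdot S\leq 2g(S)-2$ for every closed, connected surface $S\subset W$ with $g(S)\geq1$ and $S\cdot S>0$.
\item \label{i:composition} If $W=W'\cup W''$ with $b_1(W')=b_1(W'')=0$, then $I^\#(W'',\nu'')\circ I^\#(W',\nu';s')$ is the sum of the maps $I^\#(W,\nu'+\nu'';s)$ over all $s$ extending $s'$.
\item \label{i:blowup} If $e$ is the exceptional class of $W\#\cptwo$, then $I^\#(W\#\cptwo,\nu;s)$ equals $\frac12I^\#(W,\nu;s|_W)$ when $s(e)=\pm1$, and is zero otherwise.
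\item \label{i:sign} Adding a class in $H_2(W)$ to $\nu$ multiplies each $I^\#(W,\nu;s)$ by a sign.
\end{enumerate}
\end{theorem}

The group $\II(S^3)=I_*(T^3;\Z)_\gamma\cong\Z^2$ is generated by two nondegenerate flat connections, both in even grading. Up to sign, one of these generators is the relative invariant $u$ of the pair $(D^2\times T^2,\,D^2\times\{\pt\})$, and $u^\#$ spans $I^\#(S^3;\C)$. The next lemma is standard.

\begin{lemma} \label{lem:definite}
Let $Z$ be a closed, simply connected $4$-manifold with $b_2^+(Z)=0$. Then the cobordism $([0,1]\times T^3)\#Z$, with the surface $[0,1]\times\gamma$, induces an automorphism of $\II(S^3)$ which sends $u$ to $\pm u$.
\end{lemma}

\begin{proof}
Since $b_1(Z)=b_2^+(Z)=0$, an instanton on this cobordism has index $8\kappa$, where $\kappa\geq0$ is its normalized energy, just as on the product. The map therefore counts flat connections. Since $Z$ is simply connected, exactly one flat connection starts at each generator, and it ends at the same generator. Its first twisted cohomology vanishes because that of $T^3$ does, and its index is zero, so it is regular.
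\end{proof}

Now let $K\subset S^3$ be a knot. We write $X_n(K)$ for the trace of $n$-surgery, and remove a ball from it when we wish to view it as a cobordism from $S^3$. Let $\Sigma_n$ generate $H_2(X_n(K))$, and write $\Sigma$ for both $\Sigma_0$ and the corresponding generator of $H_2(S^3_0(K))$. We define
\[ \Phi_K=\II(X_0(K))(u)\in\II(S^3_0(K)), \]
which is the relative invariant of the boundary connected sum $X_0(K)\,\natural\,(D^2\times T^2)$. We then write
\[ \Phi_K^\#=\sum_{k\in\Z}y_k(K), \]
where $y_k(K)$ lies in the generalized $2k$-eigenspace of $\mu(\Sigma)$, and we let
\[ V(K)=\operatorname{span}_\C\{y_k(K)\mid k\in\Z\}\subset I^\#(S^3_0(K);\C). \]

Floer's exact triangle relates the Dehn fillings of a knot exterior along a triad of slopes. We use the version in \cite[Theorem~2.1 and \S7.5]{scaduto}, which holds over $\Z$. The bundle is trivial on the exterior and on two of the fillings. On the third filling, which we are free to choose, it is dual to the core of the filling torus; if this filling has first homology of odd order, then the associated $SO(3)$ bundle is trivial as well. The maps are induced by $2$-handle cobordisms, whose bundles are pulled back from the exterior over the product $[0,1]\times(\text{exterior})$. Taking the third filling to be $S^3$, we get for each $n\geq0$ an exact triangle
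\[ \cdots\to\II(S^3)\xrightarrow{F_n}\II(S^3_n(K))\xrightarrow{G_{n+1}}\II(S^3_{n+1}(K))\to\II(S^3)\to\cdots. \]
After trivializing the bundles on the ends, we have $F_n=\II(X_n(K),\nu_n)$ and $G_{n+1}=\II(W_{n+1},\omega_{n+1})$ for some closed surfaces $\nu_n$ and $\omega_{n+1}$. Here $W_{n+1}$ is the trace of $(-1)$-surgery on a meridian, so that
\begin{equation} \label{eq:blowup}
X_n(K)\cup W_{n+1}\cong X_{n+1}(K)\#\cptwo, \qquad \Sigma_n=\Sigma_{n+1}-e.
\end{equation}

A cobordism $W:Y_0\to Y_1$ shifts the $\Z/2\Z$ grading by $\frac12(\chi(W)+\sigma(W)+b_1(Y_1)-b_1(Y_0))$ \cite[\S7]{scaduto}. Thus $F_n$ is odd, as is the class $\Phi_K$, while the other two maps in the triangle are even. Since $\II(S^3)$ lies in even grading, it follows that
\begin{equation} \label{eq:surjective}
G_{n+1}:\II_\odd(S^3_n(K))\to\II_\odd(S^3_{n+1}(K)) \quad\text{is surjective for all } n\geq0.
\end{equation}
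We write $G^{(n)}=G_n\circ\dots\circ G_1$, with $G^{(0)}$ the identity, and we define
\[ B_n(K)=\ker\big(G^{(n)}:\II(S^3_0(K))\to\II(S^3_n(K))\big). \]
This is a $\Z/8\Z$-graded subgroup. Its complex counterpart was studied by Baldwin and Sivek in \cite[\S7]{bs-lspace}, using the nontrivial bundle on $S^3_0(K)$, and the following lemma is their argument adapted to the trivial bundle.

\begin{lemma} \label{lem:kernel}
The kernel of $G^{(n)}$ on $I^\#(S^3_0(K);\C)$ is contained in $V(K)$ for all $n\geq0$, and equals $V(K)$ for all large $n$. In particular,
\[ I^\#_\odd(S^3_n(K);\C)\cong I^\#_\odd(S^3_0(K);\C)/V(K) \quad\text{for all large } n. \]
\end{lemma}

\begin{proof}
Let $z_{n,j}=I^\#(X_n(K);s)(u^\#)$, where $s(\Sigma_n)=j$, and let $V_n$ be the span of these elements over all $j$. We have $V_0=V(K)$ by Theorem~\ref{thm:decomposition}\ref{i:eigen}, and $V_n$ contains $F_n(u^\#)$ by \ref{i:sign}. Combining \eqref{eq:blowup} with \ref{i:composition}, \ref{i:blowup}, and \ref{i:sign} gives
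\[ G_{n+1}(z_{n,j})=\pm\tfrac12z_{n+1,j-1}\pm\tfrac12z_{n+1,j+1} \]
for some choice of signs. Only finitely many $z_{n+1,j}$ are nonzero, so downward induction on $j$ shows that they all lie in $G_{n+1}(V_n)$. Thus $G_{n+1}(V_n)=V_{n+1}$, and so $G^{(n)}(V(K))=V_n$.

If $G^{(n+1)}(a)=0$, then by exactness $G^{(n)}(a)$ is a multiple of $F_n(u^\#)$, so it lies in $G^{(n)}(V(K))$. This says that $a\in V(K)+\ker G^{(n)}$, and the first claim follows by induction. If $K$ has a Seifert surface of genus $g\geq1$, then \ref{i:adjunction} shows that $V_n=0$ for $n>2g-2$, which proves the second claim. The last one then follows from \eqref{eq:surjective}.
\end{proof}

\section{A congruence from the $K3$ surface} \label{sec:parity}

If $a\in B_n(K)$, then Lemma~\ref{lem:kernel} says that $a^\#$ is a complex linear combination of the $y_k(K)$. In this section we show that the coefficients are highly constrained.

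\begin{theorem} \label{thm:parity}
Let $K\subset S^3$ be any knot, and let $a\in B_n(K)$ for some $n\geq0$. Then there are integers $c_k$, all of the same parity, such that
\[ a^\#=\sum_k c_k\,y_k(K). \]
\end{theorem}

We will prove this first for knots whose traces embed suitably in a blown-up $K3$ surface, and then pass to arbitrary knots by crossing changes. Let us write $K'\succeq K$ if $K$ is obtained from a diagram of $K'$ by changing some positive crossings to negative ones.

\begin{lemma} \label{lem:crossing}
Suppose that $K'\succeq K$. Then $X_0(K')$ embeds in $X_0(K)\#d\,\cptwo$ for some $d\geq0$, by an embedding which takes $\Sigma$ to $\Sigma$. Moreover, there is a cobordism map
\[ \psi:\II(S^3_0(K'))\to\II(S^3_0(K)) \]
such that $\psi(y_k(K'))=y_k(K)$ for all $k$, and such that $\psi(B_n(K'))\supset B_n(K)$ for all $n\geq0$.
\end{lemma}

\begin{proof}
We can change a positive crossing by blowing down a $(-1)$-framed unknot which encircles it and has linking number zero with $K'$. Attaching $2$-handles along these $d$ unknots gives cobordisms
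\[ \Psi_n:S^3_n(K')\to S^3_n(K), \qquad n\in\Z_{\geq0}\cup\{\infty\}, \]
and we have $X_0(K')\cup\Psi_0\cong X_0(K)\#d\,\cptwo$, with $\Sigma$ going to $\Sigma$. The attaching curves lie in the exterior of $K'$, so we can extend the bundles from the exact triangle trivially over the handles. We let $\psi_n$ be the map induced by $\Psi_n$, and set $\psi=\psi_0$.

Lemma~\ref{lem:definite} shows that $\psi(\Phi_{K'})=\pm\Phi_K$, and we fix the sign of $\psi$ so that this sign is positive. The generators of $H_2$ at the two ends of $\Psi_0$ are homologous, so $\psi$ commutes with $\mu(\Sigma)$. It therefore sends $y_k(K')$ to $y_k(K)$.

We use primes to denote the maps in the triangles for $K'$. The handles defining $\Psi_n$ are disjoint from those in the triangles, so they can be attached in either order, and this gives
\[ \psi_{n+1}\circ G'_{n+1}=\pm G_{n+1}\circ\psi_n, \qquad \psi_n\circ F'_n=\pm F_n\circ\psi_\infty. \]
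The cobordism $\Psi_\infty$ is a $d$-fold blow-up of $[0,1]\times S^3$. Its bundle is dual to $[0,1]\times K'$, which has zero intersection with each exceptional sphere because the linking numbers vanish. This bundle is thus trivial, and so $\psi_\infty$ is an isomorphism by Lemma~\ref{lem:definite}.

We now prove that $\psi(B_n(K'))\supset B_n(K)$ by induction, starting from $B_0(K)=0$. Given $a\in B_{n+1}(K)$, we can write $G^{(n)}(a)=F_n(\psi_\infty(v))$ for some $v\in\II(S^3)$. The class $F'_n(v)$ is odd, so by \eqref{eq:surjective} it equals $G'^{(n)}(a')$ for some $a'$, and then $a'\in B_{n+1}(K')$ by exactness. We have
\[ G^{(n)}(\psi(a'))=\pm\psi_n(F'_n(v))=\pm G^{(n)}(a), \]
so one of $a\pm\psi(a')$ lies in $B_n(K)\subset\psi(B_n(K'))$. Thus $a\in\psi(B_{n+1}(K'))$.
\end{proof}

Next, we recall from \cite{gompf,gompf-stipsicz} that the $K3$ surface is the union of a nucleus $N$ and the Milnor fiber $M$ of the singularity $x^2+y^3+z^{11}=0$. The nucleus contains an elliptic fiber $T$, with trivial normal bundle, and a section $S$ with $S\cdot T=1$. The Milnor fiber is built from a $0$-handle and twenty $2$-handles, and its intersection form is the unimodular form $2(-E_8)\oplus2H$.

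For each even integer $m>0$, we choose a primitive class $h\in H_2(M)$ with $h\cdot h=m$, which we can find in one of the hyperbolic summands. After some handleslides, $h$ is represented by a single $2$-handle. We let $L_m$ be the attaching circle of this handle, so that
\[ X_m(L_m)\subset M \quad\text{with}\quad \Sigma_m=h. \]

\begin{proposition} \label{prop:k3}
Let $m>0$ be even, and let $K'\succeq L_m$. Suppose that $a\in\II(S^3_0(K'))$ is homogeneous with respect to the $\Z/8\Z$ grading, and that
\[ a^\#=\sum_k c_k\,y_k(K') \]
for some $c_k\in\C$. Then the $c_k$ with $|k|\leq\frac m2$ are integers of the same parity.
\end{proposition}

\begin{proof}
By \eqref{eq:blowup}, the trace $X_0(L_m)$ embeds in $X_m(L_m)\#m\,\cptwo$. Applying Lemma~\ref{lem:crossing}, we get an embedding
\[ X_0(K')\subset Z=K3\#(m+d)\,\cptwo \]
which avoids $N$ and satisfies $\Sigma=h-e_1-\dots-e_m$, where $e_1,\dots,e_{m+d}$ are the exceptional classes. We join $X_0(K')$ to a tubular neighborhood of $T$ along an arc, and thus write
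\[ Z=X\cup C, \qquad X=X_0(K')\,\natural\,(D^2\times T^2), \]
where the two pieces meet along $S^3_0(K')\#T^3$.

Fix an integer $b$ with $0\leq b\leq m$. We claim that there is a class $w\in H_2(Z)$ satisfying
\begin{equation} \label{eq:w}
w\cdot T=1, \qquad w\cdot\Sigma=0, \qquad w\cdot e_j=\begin{cases}1,&j\leq b\\0,&j>b.\end{cases}
\end{equation}
Indeed, since $h$ is primitive there is some $h'\in H_2(M)$ with $h'\cdot h=b$, and we can take $w=S+h'-e_1-\dots-e_b$. For any $w$ satisfying \eqref{eq:w}, the first two conditions say that the dual line bundle restricts to $X$ as the one dual to $D^2\times\{\pt\}$. We can therefore represent $w$ by a surface which meets $X$ in exactly this disk. The relative invariant of $X$ is then $\Phi_{K'}$, and counting index-zero instantons on $C$ defines a homomorphism
\[ \lambda_w:\II(S^3_0(K'))\to\Z \]
supported in a single $\Z/8\Z$ grading. We extend it $\C$-linearly.

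The gluing theorem \cite[Chapter~6]{donaldson} expresses the Donaldson invariants of $Z$ as
\begin{equation} \label{eq:gluing}
D^w_Z\big((1+\tfrac12\pt)e^{t\Sigma}\big)=\pm\lambda_w\big(e^{t\mu(\Sigma)}\Phi^\#_{K'}\big).
\end{equation}
No power of $2$ appears here, because we glue along a connected $3$-manifold and use the determinant-$1$ gauge group throughout. On the other hand, the Donaldson series of $K3$ is $\pm e^{Q/2}$ for every bundle, where $Q$ is the intersection form \cite{km-structure}; in particular its degree-zero invariants, which count instantons, are $\pm1$ \cite{kronheimer}. The blow-up formula \cite{km-structure,fintushel-stern} then gives
\[ D^w_Z\big((1+\tfrac12\pt)e^\alpha\big)=\pm e^{\alpha\cdot\alpha/2}\prod_{j\leq b}\sinh(e_j\cdot\alpha)\prod_{j>b}\cosh(e_j\cdot\alpha). \]
Taking $\alpha=t\Sigma$, we see that the left side of \eqref{eq:gluing} is $\pm f_b(t)$, where
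\[ f_b(t)=\sinh^b(t)\cosh^{m-b}(t). \]
The right side is, up to sign, a sum over $k$ of $e^{2kt}$ times a polynomial in $t$ with constant term $\lambda_w(y_k(K'))$. Thus $\lambda_w(y_k(K'))$ is the coefficient of $e^{2kt}$ in $f_b(t)$, up to a sign which does not depend on $k$. If we define a linear functional $P$ on the span of the functions $e^{2kt}$, $|k|\leq\frac m2$, by $P(e^{2kt})=c_k$, then it follows that
\[ P(f_b)=\pm\lambda_w(a^\#)=\pm\big(\lambda_w(a)+\lambda_w(\iota a)\big). \]

The class $w+T$ also satisfies \eqref{eq:w}, and $(w+T)^2=w^2+2$. The moduli spaces defining $D^w_Z$ have dimension $-2w^2-12\pmod 8$, so $\lambda_w$ and $\lambda_{w+T}$ are supported in gradings which differ by $4$. Since $\iota a$ is homogeneous, we may replace $w$ with $w+T$ if necessary to arrange that $\lambda_w(\iota a)=0$. We conclude that
\[ P(f_b)=\pm\lambda_w(a)\in\Z \quad\text{for all } b=0,1,\dots,m. \]

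Finally, for $|k|\leq\frac m2$ we have
\[ e^{2kt}=(\cosh t+\sinh t)^{\frac m2+k}(\cosh t-\sinh t)^{\frac m2-k}=\sum_{b=0}^m n_{k,b}\,f_b(t), \]
where $n_{k,b}\in\Z$ is the coefficient of $z^b$ in $(1+z)^{\frac m2+k}(1-z)^{\frac m2-k}$. Modulo $2$ this polynomial is $(1+z)^m$. Therefore $c_k=\sum_b n_{k,b}P(f_b)$ is an integer, and
\[ c_k\equiv\sum_{b=0}^m\binom mb P(f_b)\pmod 2. \]
The right side does not depend on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Choose an even $m>0$ such that $y_k(K)=0$ for all $|k|>\frac m2$. We take the connected sum of a diagram of $K$ and a diagram of $L_m$, and we switch all of its negative crossings to get a positive diagram of some knot $K'$. Either summand of the original diagram can be unknotted by crossing changes, so both $K$ and $L_m$ are obtained by changing crossings of this positive diagram. Thus $K'\succeq K$ and $K'\succeq L_m$.

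By Lemma~\ref{lem:crossing}, we can write $a=\psi(a')$ for some $a'\in B_n(K')$. The subgroup $B_n(K')$ is graded and the desired conclusion is preserved by taking sums, so we may assume that $a'$ is homogeneous. Lemma~\ref{lem:kernel} says that
\[ (a')^\#=\sum_k c_k\,y_k(K') \]
for some $c_k\in\C$, and by Proposition~\ref{prop:k3} those with $|k|\leq\frac m2$ are integers of the same parity. We apply $\psi$ to get $a^\#=\sum_k c_k\,y_k(K)$. The terms with $|k|>\frac m2$ vanish, so we may replace their coefficients with $c_0$.
\end{proof}

\section{Zero-surgery on L-space knots} \label{sec:lspace}

In this section we prove Theorem~\ref{thm:general}. Given a diffeomorphism $S^3_0(J)\cong S^3_0(K)$, we will use it to identify these manifolds, along with the balls where $T^3$ is attached. We orient $J$ so that the two classes called $\Sigma$ agree. The elements $y_k(J)$ and $y_k(K)$ then lie in the same generalized eigenspace, and we first compare them when $k=0$.

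\begin{proposition} \label{prop:middle}
Suppose that $X_0(K)$ embeds in a closed, simply connected, negative definite $4$-manifold $Z$, and that $S^3_0(J)\cong S^3_0(K)$. Then there is a linear functional on $I^\#(S^3_0(K);\C)$ which takes each of $y_0(K)$ and $y_0(J)$ to $\pm1$.
\end{proposition}

\begin{proof}
Let $Y=S^3_0(K)$, and write $Z=X_0(K)\cup_Y E$. We form the closed manifold
\[ Z'=X_0(J)\cup_Y E. \]
Both traces are simply connected, so $\pi_1(Z')$ and $\pi_1(Z)$ are each the quotient of $\pi_1(E)$ by the normal closure of the image of $\pi_1(Y)$. Thus $Z'$ is simply connected. It has the same Euler characteristic and signature as $Z$, so it is negative definite.

We build a cobordism from $Y\#T^3$ to $T^3$ by attaching a $3$-handle along the connected sum sphere and then capping off $Y$ with $E$. Together with the surface $[0,1]\times\gamma$, it induces a map
\[ \lambda:\II(Y)\to\II(S^3). \]
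Gluing this cobordism to $X_0(K)\,\natural\,(D^2\times T^2)$ produces $Z\#(D^2\times T^2)$, and likewise for $J$ and $Z'$. Lemma~\ref{lem:definite} therefore says that $\lambda(\Phi_K)=\pm u$ and $\lambda(\Phi_J)=\pm u$.

The class $\Sigma$ has square zero, so it vanishes in $H_2(Z)$. The map $H_2(E)\to H_2(Z)$ is injective, because $H_3(Z,E)\cong H^1(X_0(K))=0$, so $\Sigma$ is already nullhomologous in $E$. Hence $\lambda\circ\mu(\Sigma)=0$ over $\C$, and $\lambda$ vanishes on each generalized eigenspace of $\mu(\Sigma)$ with nonzero eigenvalue. It follows that
\[ \lambda(y_0(K))=\lambda(\Phi_K^\#)=\pm u^\#, \qquad \lambda(y_0(J))=\lambda(\Phi_J^\#)=\pm u^\#, \]
and we identify $I^\#(S^3;\C)$ with $\C$ by sending $u^\#$ to $1$.
\end{proof}

Following \cite{bs-lspace}, we call $J$ an \emph{instanton L-space knot} if some positive surgery $Y$ on $J$ satisfies $\dim I^\#(Y;\C)=|H_1(Y;\Z)|$, or equivalently $I^\#_\odd(Y;\C)=0$. The congruence lets us carry the information in Proposition~\ref{prop:middle} to all of the other eigenspaces.

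\begin{theorem} \label{thm:instanton}
Suppose that $K$ satisfies conditions \ref{i:mod2} and \ref{i:definite} of Theorem~\ref{thm:general}. If $S^3_0(J)\cong S^3_0(K)$, then $J$ is an instanton L-space knot.
\end{theorem}

\begin{proof}
Let $Y=S^3_0(K)$, and take $n$ as in \ref{i:mod2}. Since $I^\#(S^3_n(K);\F)$ has both dimension and Euler characteristic equal to $n$, its odd part is zero. The universal coefficient theorem then says that $\II_\odd(S^3_n(K))\otimes\F=0$, so $\II_\odd(S^3_n(K))$ is a finite group of some odd order $r$. This has two consequences. First, $G^{(n)}$ vanishes on $I^\#_\odd(Y;\C)$, and so
\[ V(K)=I^\#_\odd(Y;\C) \]
by Lemma~\ref{lem:kernel}. Second, the class $\Phi_J\in\II_\odd(Y)$ satisfies $r\,\Phi_J\in B_n(K)$.

According to Theorem~\ref{thm:parity}, we can now write
\[ r\,\Phi_J^\#=\sum_k c_k\,y_k(K) \]
for some integers $c_k$ of the same parity. Projecting onto each generalized eigenspace of $\mu(\Sigma)$ gives
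\[ r\,y_k(J)=c_k\,y_k(K) \quad\text{for all } k. \]
When $k=0$, Proposition~\ref{prop:middle} tells us that $c_0=\pm r$, which is odd. Then every $c_k$ is odd, and in particular nonzero. We deduce that
\[ V(J)=V(K)=I^\#_\odd(Y;\C). \]
But now Lemma~\ref{lem:kernel}, applied to $J$, says that $I^\#_\odd(S^3_\ell(J);\C)=0$ for all large $\ell$.
\end{proof}

In order to apply Theorem~\ref{thm:bs-lspace}, we need to return to Heegaard Floer homology, which we take with coefficients in $\F$. The following is a routine application of the surgery formula.

\begin{lemma} \label{lem:hf}
Let $J$ be a knot of genus $g\geq1$ with $\tau(J)=g$. Then $\dim\hfhat(S^3_0(J))\geq4g-2$, with equality if and only if $J$ is an L-space knot.
\end{lemma}

\begin{proof}
By \cite{osz-integer}, the group $\hfhat(S^3_0(J))$ is the direct sum over $s\in\Z$ of the homologies of the mapping cones of
\[ \hat v_s+\hat h_s:\hat A_s\to\hat B. \]
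Here $H_*(\hat B)\cong\F$, and the groups $H_*(\hat A_s)$ are the $\mathrm{Spin}^c$ summands of $\hfhat$ of a large surgery on $J$. They are all nonzero, and $J$ is an L-space knot exactly when they are all $1$-dimensional.

On homology, $\hat v_s$ is an isomorphism for $s\geq g$, and it is zero for $s<\tau(J)=g$. By symmetry, $\hat h_s$ is an isomorphism for $s\leq-g$ and zero for $s>-g$. Thus for $|s|\geq g$ we have $H_*(\hat A_s)\cong\F$ and the cone is acyclic, while for $|s|<g$ both maps vanish. It follows that
\[ \dim\hfhat(S^3_0(J))=\sum_{|s|<g}\big(\dim H_*(\hat A_s)+1\big), \]
and the lemma is immediate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $S^3_0(J)\cong S^3_0(K)$. Then $J$ and $K$ have the same genus $g$ \cite{gabai}, so we may assume that $g\geq1$. Theorem~\ref{thm:instanton} says that $J$ is an instanton L-space knot. It is therefore strongly quasipositive \cite[Theorem~1.15]{bs-lspace}, and this implies that $\tau(J)=g$ \cite{livingston}. We also have $\tau(K)=g$, because $K$ is an L-space knot \cite{osz-lens}. Applying Lemma~\ref{lem:hf} to $K$, we get
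\[ \dim\hfhat(S^3_0(J))=\dim\hfhat(S^3_0(K))=4g-2, \]
and then the same lemma shows that $J$ is an L-space knot. By Theorem~\ref{thm:bs-lspace}, it is isotopic to $K$.
\end{proof}

\section{Torus knots, algebraic knots, and Berge knots} \label{sec:examples}

It remains to verify the hypotheses of Theorem~\ref{thm:general} for the knots in Theorem~\ref{thm:main}. We will say that a rational homology sphere $Y$ is an \emph{L-space in both theories} if
\[ \dim\hfhat(Y;\F)=\dim I^\#(Y;\F)=|H_1(Y;\Z)|. \]
The branched double cover of any quasi-alternating link has this property, by \cite{osz-branched} and \cite[Corollary~1.2]{scaduto}. In particular, so does every lens space.

\begin{proposition} \label{prop:positive}
Let $K$ be a knot with a positive diagram, and suppose for some integer $n>0$ that $S^3_n(K)$ is an L-space in both theories. Then $0$ is a characterizing slope for $K$.
\end{proposition}

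\begin{proof}
By assumption, $K$ is an L-space knot satisfying condition \ref{i:mod2} of Theorem~\ref{thm:general}. A positive diagram can be turned into a diagram of the unknot $U$ by crossing changes, so $K\succeq U$. Since $X_0(U)=S^2\times D^2$ embeds in $S^4$, Lemma~\ref{lem:crossing} shows that $X_0(K)$ embeds in $S^4\#d\,\cptwo$ for some $d$. This is condition \ref{i:definite}, so Theorem~\ref{thm:general} applies.
\end{proof}

For algebraic knots we will also need the following standard observation.

\begin{lemma} \label{lem:larger}
If $S^3_n(K)$ is an L-space in both theories for some integer $n>0$, then so is $S^3_r(K)$ for every rational $r\geq n$.
\end{lemma}

\begin{proof}
Starting from $\frac n1$ and $\frac10$, we can reach any such $r$ by repeatedly forming the mediant $\frac{a+c}{b+d}$ of two slopes $\frac ab$ and $\frac cd$ at distance one. The three corresponding surgeries fit into an exact triangle in each theory. In the instanton case we can take all three bundles to be trivial, as in Section~\ref{sec:background}, because at least one of the numerators is odd. If the lemma holds for $\frac ab$ and $\frac cd$, then each Floer homology group of the mediant has dimension at most $a+c$ by exactness. This is also its Euler characteristic, so equality holds.
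\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Mirroring a knot reverses the orientation of its $0$-surgery, so $0$ is characterizing for a knot if and only if it is characterizing for the mirror. We may also assume by \cite{gabai} that $K$ is nontrivial.

If $K$ is a torus knot, then up to mirroring it is $T_{p,q}$ with $p,q\geq2$. This is a positive knot on which $(pq-1)$-surgery is a lens space \cite{moser}, so Proposition~\ref{prop:positive} applies.

If $K$ is a Berge knot, then up to mirroring it is the closure of a positive braid, by a result of Teragaito; see \cite[\S5.7]{hill-murasugi} and \cite[\S3]{yamada}. It has an integral lens space surgery, whose slope must be positive by \cite{osz-lens} since $\tau(K)>0$. Again Proposition~\ref{prop:positive} applies.

Finally, let $K$ be an algebraic knot. Then $K$ is the last in a sequence of knots $K_1,\dots,K_\ell$, where $K_1=T_{p_1,q_1}$ with $p_1,q_1\geq2$, and $K_{j+1}$ is the $(p_{j+1},q_{j+1})$-cable of $K_j$. Here $p_{j+1}\geq2$ is the winding number, and
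\[ q_{j+1}>p_jq_jp_{j+1}; \]
see \cite{eisenbud-neumann}. We claim that $K_j$ is the closure of a positive braid with $w_j<p_jq_j$ crossings, and that $(p_jq_j-1)$-surgery on $K_j$ is an L-space in both theories. This is clear for $j=1$, so we assume it for $K_j$ and write $(p,q)=(p_{j+1},q_{j+1})$. Since $q>pw_j$, the standard braid for $K_{j+1}$ is positive, and it has
\[ p^2w_j+(p-1)(q-pw_j)=pw_j+(p-1)q<pq \]
crossings. Moreover, Gordon \cite{gordon} showed that
\[ S^3_{pq-1}(K_{j+1})\cong S^3_{(pq-1)/p^2}(K_j), \]
and this is an L-space in both theories by Lemma~\ref{lem:larger}, because $(pq-1)/p^2>p_jq_j-1$. The claim follows by induction, and we apply Proposition~\ref{prop:positive} to $K=K_\ell$.
\end{proof}

\begin{remark}
In Theorem~\ref{thm:general}, condition \ref{i:mod2} is used to put an odd multiple of $\Phi_J$ in the subgroup $B_n(K)$ where the congruence holds, and condition \ref{i:definite} is used only to show that $c_0$ is odd. We expect that \ref{i:definite} could be removed given a suitable equivariant instanton homology for $3$-manifolds with $b_1=1$, but we have not proved this. Doing so would show that $0$ is a characterizing slope for every knot with a lens space surgery, without appeal to the Berge conjecture.
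\end{remark}

\end{document}
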